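\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem*{teo*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{af}{Claim}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\st}{\mathsf t}
\newcommand{\eps}{\varepsilon}

\title[Partial hyperbolicity and fundamental groups]{Partial hyperbolicity and fundamental groups in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented group is the fundamental group of a
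closed $6$-manifold carrying a partially hyperbolic diffeomorphism whose
stable, center and unstable bundles all have dimension two. In particular,
a two-dimensional center is possible on a simply connected manifold. The
main tool is a surgery which makes an invariant circle null-homotopic and
keeps partial hyperbolicity.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection{} In low dimensions, a partially hyperbolic splitting
$E^s\oplus E^c\oplus E^u$ places strong restrictions on the manifold.
Brin, Burago and Ivanov \cite{BBI,BI} showed that a $3$-manifold with such
a splitting has infinite fundamental group, and that if this group is
abelian then the action on homology is itself partially hyperbolic. Potrie
\cite{Po} went from there to the integrability of the bundles in $\TT^3$,
and this led to a classification for virtually solvable fundamental groups
(see \cite{HP}). In dimension $4$ one of the bundles is a line field, so
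the Euler characteristic vanishes and the fundamental group is again
infinite.

These results raise the question of how much topology is forced by partial
hyperbolicity in general. Gogolev, Ontaneda and Rodriguez Hertz
\cite{GORH} found simply connected examples in every dimension $\geq 6$.
They are torus bundles over a $4$-manifold, and the whole base lies in the
center. One could still expect obstructions when the center is small, which
is the setting of much of the theory. We know of no example in the
literature with finite fundamental group and center of dimension at most
two.

\subsubsection{} We show that a two-dimensional center imposes no
restriction on the fundamental group.

\begin{teo*}
Every finitely presented group is the fundamental group of a closed
$6$-manifold which admits a partially hyperbolic diffeomorphism with
two-dimensional center.
\end{teo*}

\begin{cor*}
There is a partially hyperbolic diffeomorphism with two-dimensional center
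on a closed simply connected $6$-manifold.
\end{cor*}

The case of one-dimensional center is not settled here (Question
\ref{Q}). The examples are not transitive, and we make no claim about their
dynamical coherence.

\subsubsection{} Our manifolds are also torus bundles over $4$-manifolds,
and the idea of killing the fundamental group of the fiber with an
equivariant Euler class is taken from \cite{GORH}. The difference is that
the base now carries strong directions. Their number changes from one
invariant set to another, and the fiber makes up for the change by means of
a shear. This use of a shear is due to Rodriguez Hertz, Rodriguez Hertz and
Ures \cite{HHU}, and it was developed by Hammerlindl \cite{H1,H2}. We check
domination by excluding bounded orbits, as in \cite{SS,M} and \cite{H1}.
The slow radial interpolation in Section \ref{S7} is in the spirit of
Katok \cite{K}. Other surgeries for partially hyperbolic systems, by
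blow-up, are due to Gogolev \cite{G}.

Two further ingredients are needed. The first is a local model for
replacing $S^1\times D^3$ by $D^2\times S^2$ along an invariant circle. The
second deals with a conflict of rates. The Euler class forces the fiber to
expand at the same rate as the base does in homology, while domination
requires the base to be faster on some invariant sets. We gain the missing
expansion by moving those sets along the monodromy of the base.

\section{Definitions and some known results}

\subsection{Partial hyperbolicity}
A diffeomorphism $f$ of a closed manifold $M$ is \emph{partially
hyperbolic} if there are a continuous invariant splitting
$TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles and $n>0$ such that
\[
\|Df^nv^s\|<\|Df^nv^c\|<\|Df^nv^u\|,\qquad \|Df^nv^s\|<1<\|Df^nv^u\|
\]
for all unit vectors $v^\sigma\in E^\sigma(x)$ and all $x\in M$. This is
strong partial hyperbolicity in the pointwise sense of \cite{Po}. The
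definition makes sense for linear cocycles over $f$, and it is a
$C^0$-open condition on the cocycle.

Throughout the paper
\[
A=\begin{pmatrix}2&1\\1&1\end{pmatrix},
\]
and $\lambda=e^T$ is its largest eigenvalue. Note that $\det(A-I)=-1$. We
use coordinates on $\RR^2$ in which $A=\operatorname{diag}(e^T,e^{-T})$.

\subsection{Exponential dichotomies}\label{S22}
Let $(L_j)_{j\in\ZZ}$ be a bounded sequence of matrices with bounded
inverses. A \emph{solution} is a sequence with $v_{j+1}=L_jv_j$. There is a
\emph{dichotomy of index $k$} on a half-line, or on $\ZZ$, if the solutions
split there into an exponentially contracted space and a $k$-dimensional
exponentially expanded one, with angle bounded below. A sequence with a
dichotomy on $\ZZ$ is \emph{hyperbolic}. We apply these words to linear
differential equations along an orbit, by writing their time-$T$ maps in
arbitrary orthonormal frames. The following facts are standard \cite{C}.

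\begin{itemize}
\item[(D1)] A sequence is hyperbolic if and only if it has dichotomies of
the same index on both half-lines and no non-zero bounded solution.
\item[(D2)] If the diagonal blocks of a block triangular sequence have
dichotomies, so does the sequence, and the indices add.
\item[(D3)] Along a half-orbit converging to a compact invariant set over
which the equation is uniformly hyperbolic, there is a dichotomy of the
same index.
\end{itemize}

\begin{lema}\label{Llimit}
Let $\cX_n$ be shift-invariant families of sequences, uniformly bounded
together with their inverses. Suppose that every termwise limit of
sequences $x_i\in\cX_{n_i}$, $n_i\to\infty$, is hyperbolic of index $k$.
Then for large $n$ the family $\cX_n$ is uniformly hyperbolic of index $k$.
\end{lema}

\begin{proof}
The set $\cX$ of limits is compact and invariant, and it has no non-zero
bounded solutions. By compactness there is $N$ such that every non-zero
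solution satisfies $\max_{|j|\le N}|v_j|>2|v_0|$. If $v$ is bounded in the
future and $M_i=\sup_{j\ge i}|v_j|$, this gives $M_{i+N}\le M_i/2$. Hence
$M_0$ is attained in the first $N$ steps, and $v$ decays with uniform
constants. The same holds in the past, so $\cX$ is uniformly hyperbolic.
Its invariant cone fields extend to a neighborhood, which contains $\cX_n$
for large $n$.
\end{proof}

\subsection{Torus bundles}\label{S23}
Principal $\TT^2$-bundles $M\to B$ are classified by their Euler class
$e\in H^2(B;\ZZ^2)$. The boundary map $\pi_2(B)\to\pi_1(\TT^2)$ is the
evaluation of $e$. If $g$ is a diffeomorphism of $B$ with $g^*e=Ae$, then
$g$ lifts to a diffeomorphism $f_0$ of $M$ such that
$f_0(x+y)=f_0(x)+Ay$ for $y\in\TT^2$ (see \cite{GORH}).

\section{Precise statement of results and organization of the paper}

\subsection{Statement of results}

\begin{teoA}
Let $G$ be a finitely presented group. There are a closed $6$-manifold $M$
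with $\pi_1(M)\cong G$ and a $C^\infty$ partially hyperbolic diffeomorphism
$f\colon M\to M$ with
\[
\dim E^s=\dim E^c=\dim E^u=2 .
\]
\end{teoA}

We obtain $f$ by twisting the following skew product.

\begin{teoB}
Let $G$ be a finitely presented group. There are a closed $4$-manifold $B$,
a $C^\infty$ diffeomorphism $g$ of $B$ and a $C^\infty$ map
$H\colon B\to\RR^2$ such that:
\begin{itemize}
\item[(i)] $\pi_1(B)\cong G$, and $g$ induces an inner automorphism of it;
\item[(ii)] $\lambda$ is an eigenvalue of $g_*$ on $H_2(B;\RR)$;
\item[(iii)] the map $(x,y)\mapsto(g(x),Ay+H(x))$ of $B\times\TT^2$ is
partially hyperbolic, with three bundles of dimension two.
\end{itemize}
\end{teoB}

\subsection{Organization of the paper}
Section \ref{S4} deduces Theorem A from Theorem B and gives a criterion for
domination. Section \ref{S5} builds a flow on the product of a surface and
the mapping torus of $A$. Section \ref{S6}, which can be read independently
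of Section \ref{S5}, studies the local model. Section \ref{S7} inserts the
model into the flow and proves Theorem B, with $g$ a return map.

\section{Preliminary results}\label{S4}

\subsection{Theorem B implies Theorem A}
The ring $\ZZ[\lambda]$ is the ring of integers of $\mathbb Q(\sqrt5)$, a
principal ideal domain, and $\ZZ^2$ with the action of $A$ is a free module
of rank one over it. By (ii), the module
\[
H_2(B;\ZZ)\big/(g_*^2-3g_*+1)H_2(B;\ZZ)
\]
has positive rank. So there is a surjection $e_0\colon H_2(B;\ZZ)\to\ZZ^2$
with $e_0\circ g_*=A\circ e_0$. Lift it to $e\in H^2(B;\ZZ^2)$. Then
$g^*e-Ae$ lies in $\operatorname{Ext}(H_1(B),\ZZ^2)$. By (i), $g^*-A$ acts
on this group as $I-A$, which is invertible. Hence we can choose the lift
so that $g^*e=Ae$. Let $p\colon M\to B$ and $f_0$ be given by
\S\ref{S23}.

The group $\ZZ^2/e_0(\pi_2B)$ is a quotient of
$H_2(B)/\pi_2(B)=H_2(G)$, on which $g$ acts trivially. So $A$ acts
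trivially on it, and it vanishes because $A-I$ is invertible. The homotopy
sequence of the bundle gives $\pi_1(M)\cong G$.

A connection identifies $TM$ with $p^*(TB\oplus\RR^2)$. In these terms
$Df_0(\xi,y)=(Dg\,\xi,Ay+\alpha(\xi))$ for an $\RR^2$-valued $1$-form
$\alpha$ on $B$. Put $f(x)=f_0(x)+\Lambda H(p(x))$. After dividing $y$ by
$\Lambda$, the derivative of $f$ is
\[
(\xi,y)\mapsto\bigl(Dg\,\xi,\ Ay+dH(\xi)+\Lambda^{-1}\alpha(\xi)\bigr).
\]
For large $\Lambda$ this is close to the cocycle in (iii), so $f$ is
partially hyperbolic. \qed

\subsection{Admissible orbits}
Our flows live on $5$-manifolds with a fibration $\st$ over $\RR/T\ZZ$, and
they satisfy $\dot\st=1$. A \emph{variation} along an orbit is a solution
$\xi(t)\in\ker d\st$ of the linearized equation. Fix a number $\gamma>0$, a
smooth function $h$ and a continuous \emph{weight} $c\ge1/2$. We consider
the system
\begin{equation}\label{sys}
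\xi\ \text{is a variation},\qquad \dot y=\gamma y+dh(\xi),
\end{equation}
with all solutions multiplied by $\exp(-\int_0^tc)$. The words bounded,
dichotomy and hyperbolic always refer to the weighted solutions. The form
$dh$ will be bounded along each orbit.

An end of an orbit, past or future, has \emph{type $i\in\{1,2\}$} if the
variations have a dichotomy of index $i$ along it, and $c$ is eventually
constant, with $c<\gamma$ for $i=1$ and $c>\gamma$ for $i=2$. We call the
orbit $i\to j$ if its past has type $i$ and its future has type $j$.

\begin{defi}
An orbit is \emph{admissible} if one of the following holds:
\begin{itemize}
\item[-] it is $1\to1$ or $2\to2$, and it has no non-zero bounded
variation;
\item[-] it is $2\to1$, and for every non-zero bounded variation $\xi$ the
function $dh(\xi(t))$ does not change sign and is not identically zero.
\end{itemize}
\end{defi}

\begin{lema}\label{Ladm}
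Along an admissible orbit, \eqref{sys} is hyperbolic of index $2$. The same
holds if $h$ is multiplied by a positive constant.
\end{lema}

\begin{proof}
By (D2) there are dichotomies of index $2$ on both half-lines. Let
$(\xi,y)$ be a bounded solution. If $\xi=0$, then $y=y_0e^{\gamma t}$. The
future has type $1$ or the past has type $2$, so $y_0=0$. If $\xi\ne0$, the
orbit is $2\to1$, and $e^{-\gamma t}y(t)\to0$ at both ends. Then
$\int_\RR e^{-\gamma t}dh(\xi(t))\,dt=0$, a contradiction. Now apply (D1).
\end{proof}

We fix a smooth nondecreasing function $k\colon\RR\to\RR$ with
$\{k'>0\}=(-0.6,-0.4)$. It will be used to define $h$.

\section{A flow on the product of a surface and a mapping torus}\label{S5}

\subsection{The surface}

\subsubsection{} Choose a list $g_0=1,g_1,\dots,g_n$ of elements of $G$,
with $n\ge1$ and repetitions allowed. We require it to be closed under
inversion and to contain the generators and all initial subwords of the
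relators of a finite presentation. Let $\mathcal R$ be the set of triples
$(i,j,l)$ with $g_ig_jg_l=1$. These relations, together with $g_0=1$,
present $G$.

Let $\Gamma$ be the graph with four cyclically ordered vertices, three
consecutive pairs being joined by edges $x_i$, $y_i$, $z_i$ respectively
($0\le i\le n$), and the last pair by one edge $d$. Killing the loops
$x_iy_jz_ld$, $(i,j,l)\in\mathcal R$, turns $\pi_1(\Gamma)$ into $G$.
Indeed, collapse the tree $x_0y_0z_0$. The triple $(0,0,0)$ gives $d=1$.
If $g_{\bar\imath}=g_i^{-1}$, the triples $(\bar\imath,i,0)$,
$(\bar\imath,0,i)$, $(i,\bar\imath,0)$ and $(0,\bar\imath,i)$ give
$x_i=y_i=z_i$. What remains is the presentation above. Every edge occurs in
one of these loops.

\subsubsection{} Let $F$ be the closed oriented surface which bounds a
thickening of $\Gamma$, so that $\chi(F)<0$. Each edge gives a handle, and
the meridians of the handles normally generate the kernel of
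$\pi_1(F)\to\pi_1(\Gamma)$. Choose a Morse function
$\theta\colon F\to\RR/2\pi\ZZ$ which follows the cyclic order of $\Gamma$,
as follows. The set $\{|\cos2\theta|\ge1/3\}$ consists of four annuli
without critical points, one for each vertex; we call them the
\emph{collars}. Between two collars, the level circle splits into the
meridians of the handles, and these then merge again. The four circles
$\{\sin2\theta=0\}$ are the \emph{marks}.

Choose a smooth map $\varphi\colon F\to\RR/T\ZZ$ which is a diffeomorphism
on each level circle in the collars. It exists because there is a closed
curve which meets each level once. On the collars we use the coordinates
$(\theta,\iota)$, with $\iota=\varphi$.

A \emph{cycle} is a closed curve which avoids the critical points, is
mapped diffeomorphically by $\theta$, and has $\iota$ constant in each
collar. For each triple in $\mathcal R$, take a cycle through the
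corresponding four handles. Take also the four cycles obtained from it by
adding one turn around one of those handles. Call all these cycles
$\gamma_1,\dots,\gamma_J$; they may cross each other. Killing them kills
all the meridians, so
\begin{equation}\label{pi1F}
\pi_1(F)/\langle\!\langle\gamma_1,\dots,\gamma_J\rangle\!\rangle\cong G .
\end{equation}
Let $n_j$ be the degree of $\varphi$ on $\gamma_j$. A turn around the
handle $d$ changes the degree by one, so two of the $n_j$ are consecutive.
By adding to $\varphi$ a function of $\theta$ which vanishes on the collars
and has large degree, we make all the $n_j$ as large as we like.

\subsection{The flow}

\subsubsection{} Let $N=\TT^2\times\RR/(x,s+T)\sim(Ax,s)$ and
$S=\partial_s$. There are vector fields $e_u,e_s$ tangent to the tori with
$[e_u,S]=e_u$ and $[e_s,S]=-e_s$. Near a closed orbit of $S$ there are
coordinates $(z,w,s)$ in which $e_u=\partial_z$, $e_s=\partial_w$ and
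\[
S=\partial_s+Y,\qquad Y=z\partial_z-w\partial_w .
\]
The matrix $A^n$ has $\lambda^n+\lambda^{-n}-2$ fixed points. As the $n_j$
are large, we can choose distinct closed orbits $O_j$ of $S$, with periods
$p_jT$ such that $p_j$ divides $n_j$. Let $\chi_j\colon N\to[0,1]$ be
functions of $R=\sqrt{z^2+w^2}$ with small disjoint supports, equal to $1$
near $O_j$ and with $|R\chi_j'(R)|\le1/2$. Put $\chi_*=\sum\chi_j$.

Let
\[
\cB_0=F\times N,\qquad \st=s-\varphi .
\]
The fiber $B_0=\{\st=0\}$ is a $\TT^2$-bundle over $F$, whose monodromy
along $\gamma_j$ is $A^{\pm n_j}$.

\subsubsection{} Choose vector fields $Z_0,\dots,Z_J$ on the regular part
of $F$, with $d\theta(Z_j)=1$ and $Z_j=\partial_\theta$ on the collars. For
$j\ge1$ we require that $\gamma_j$ and all nearby orbits of $Z_j$ close up
after one turn. Let $b\colon F\to[0,1]$ be smooth, equal to $0$ near the
critical points, and equal to $1$ on the collars and near the cycles. Let
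$\nu(\theta)$ be equal to $1$ near the marks and supported in
$\{|\cos2\theta|>0.8\}$. Define on $\cB_0$
\begin{align*}
V&=-6\,b\sin2\theta\,\Bigl(Z_0+\sum_j\chi_j(Z_j-Z_0)\Bigr),\\
W&=\nu(\theta)\bigl((1-\chi_*)(\partial_\iota+S)+\chi_*Y\bigr),\\
X&=V+\bigl(1+d\varphi(V)\bigr)S+\mu W ,
\end{align*}
where $\mu\ge0$ is small. Then $d\st(X)=1$ and
$\dot\theta=-6b\sin2\theta$. So $\theta$ is monotone along orbits and does
not cross the marks. Each end of an orbit converges to the part of $\cB_0$
over a mark, or to $\{b=0\}$. The marks where $\cos2\theta=1$ are
attracting and the other two are repelling.

The term $\mu W$ gives the extra expansion announced in the introduction.

\begin{lema}\label{Lrates}
Over $\{b=0\}$ the variations have rates $1,0,0,-1$. Near the marks, the
equation for $\delta\theta$ splits off, with rate $-12\cos2\theta$. For
small $\mu$, over the marks the other three directions split into line
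bundles with uniform rates $\ge1+\mu/4$, $O(\mu)$ and $\le-1-\mu/4$.
\end{lema}

\begin{proof}
Both $b$ and $db$ vanish on $\{b=0\}$, which gives the first statement.
Near the marks, $X$ is the product of $-6\sin2\theta\,\partial_\theta$ and
$S+\mu W$. In the frame $(\partial_\iota+S,e_u,e_s)$, the variational
equation of the second factor has matrix
$\operatorname{diag}(0,1,-1)+\mu\mathcal W$, with $\mathcal W$ bounded. We
have
\[
[e_u,W]=e_u+(e_u\chi_*)(Y-\partial_\iota-S).
\]
So the diagonal entry of $\mathcal W$ at $e_u$ is
$1+z\partial_z\chi_*\ge1/2$. Likewise the entry at $e_s$ is at most $-1/2$.
The invariant line bundles make angles $O(\mu)$ with the frame. Hence the
extreme rates have modulus at least $1+\mu/2-O(\mu^2)$.
\end{proof}

Let $h=k(\cos2\theta)$. Let $c(\theta)$ be a weight equal to $1/2$ where
$\cos2\theta\ge-0.8$ and to $1+\mu/8$ where $\cos2\theta\le-0.9$.

\begin{prop}\label{Pbulk}
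For small $\mu>0$, every orbit of $X$ is admissible for $\gamma=1$ and
these $c$ and $h$.
\end{prop}

\begin{proof}
We first use $\gamma=3/4$ and a weight $c'$ defined like $c$, with $7/8$ in
place of $1+\mu/8$. By Lemma \ref{Lrates} and (D3), for all small
$\mu\ge0$, ends at repelling marks have type $2$ and all other ends have
type $1$. There are no orbits $1\to2$. Put $\tau=\log|\tan\theta|$. During
the passage through a collar $\dot\tau=-12$, so $\delta\tau$ is constant.
An orbit crosses the support of $dh$ at most once, and there
\[
dh(\xi)=-k'(\cos2\theta)\sin^22\theta\;\delta\tau .
\]
Thus $dh(\xi)$ never changes sign.

Suppose that $\mu=0$, and let $\xi$ be a bounded variation. The field $X$
is tangent to the integrable distribution $TF\oplus\RR S$. Modulo this
distribution, the $e_u$ and $e_s$ components of $\xi$ have rates
$\pm(1+d\varphi(V))$. As $|V|\le C|\dot\theta|$, the function $d\varphi(V)$
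is integrable along the orbit. So both components vanish, and $\xi$ is
determined by its projection to $TF$. This projection decays exponentially
in the past. If it is not zero, then the past end is at a repelling mark,
and $\delta\iota=0$, $\delta\theta\ne0$ near that mark. The orbit cannot lie
over the mark, since $\delta\theta$ would be unbounded in the future. So it
is $2\to1$, and it crosses the support of $dh$ with $\delta\tau\ne0$. Hence
all orbits are admissible.

By Lemmas \ref{Ladm} and \ref{Llimit}, system \eqref{sys} for $(3/4,c')$
remains hyperbolic for small $\mu>0$. Let $\xi$ be a bounded variation for
such a $\mu$. If the orbit is $1\to1$ or $2\to2$, the scalar equation in
\eqref{sys} is hyperbolic. Then $\xi$ extends to a bounded solution, so
$\xi=0$. If $dh(\xi)\equiv0$, then $(\xi,0)$ is a bounded solution, and
again $\xi=0$. So all orbits are still admissible for $(3/4,c')$.

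Finally, by Lemma \ref{Lrates} no rate over the repelling marks lies
between $7/8$ and $1+\mu/8$. So the data $(3/4,c')$ and $(1,c)$ have the
same types and the same bounded variations.
\end{proof}

From now on $\mu>0$ is fixed.

\subsection{Tubes}\label{S53}

\subsubsection{} Near $\gamma_j\times O_j$ we have $\chi_j=b=1$. Take
coordinates $(\theta,\iota)$ near $\gamma_j$ in which
$Z_j=\partial_\theta$ and $\gamma_j=\{\iota=0\}$; on each collar the new
$\iota$ differs from the old one by a constant. As $p_j$ divides $n_j$, the
function $\st$ lifts to a coordinate with values in $\RR/p_jT\ZZ$. Replace
$(z,w)$ by $(e^{-\phi}z,e^{\phi}w)$, where
$\phi=\varphi(\theta,\iota)-\varphi(\theta,0)$ is a small real function.
Writing $\zeta=(z,w,\iota)$, the flow becomes
\begin{equation}\label{lin}
\dot\theta=-6\sin2\theta,\qquad
\dot\zeta=\bigl(m(\theta)z,\,-m(\theta)w,\,0\bigr),\qquad \dot\st=1 .
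\end{equation}
Here $m=m_j=1-6\sin2\theta\,\partial_\theta\varphi(\theta,0)+\mu\nu$, which
equals $1+\mu$ near the marks. After rescaling $\zeta$, this holds on
disjoint \emph{tubes} $\{|\zeta|\le1\}$. Their \emph{axes} $\{\zeta=0\}$
are the tori $\gamma_j\times O_j$.

\subsubsection{} Let $\varrho$ be a smooth concave nondecreasing function
on $[0,1]$ which is the identity near $0$ and constant near $1$. The
\emph{cone metric} on $\ker d\st$ is
$d\zeta^2+\varrho(|\zeta|)^2d\theta^2$ in the tubes, extended smoothly
outside them.

\begin{lema}\label{Lcone}
The following orbits are admissible for $\gamma=1$, $c$ and $h$:
\begin{itemize}
\item[(a)] the orbits of $X$ off the axes, with the cone metric;
\item[(b)] the orbits of \eqref{lin} with $\zeta\in\RR^3\setminus\{0\}$ and
the metric $d\zeta^2+|\zeta|^2d\theta^2$, for any smooth $m$ whose values
at the marks lie in $[1+\mu,2]$.
\end{itemize}
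\end{lema}

\begin{proof}
In (a), ends at $\{b=0\}$ stay away from the tubes. Near the marks, the
change of metric only affects the equation for $\delta\theta$, which splits
off. It changes its rate, which tends to $\pm12$, by at most $2$. So the
types and the bounded variations are those of Proposition \ref{Pbulk}.

In (b) the equation is block triangular, and the types are read from the
diagonal as before. A bounded variation with $\delta\theta=0$ has
components with rates $m,-m,0$, so it vanishes. A bounded variation with
$\delta\theta\ne0$ can only occur off the marks. There the orbit is $2\to1$
and $\delta\tau$ is a non-zero constant.
\end{proof}

\section{The local model}\label{S6}

In this section we omit the coordinate $\st$, which plays no role.

\subsection{Definition}

\subsubsection{} Let $\kappa=1/8$. Write each $\zeta\ne0$ as
\[
\zeta=(r\omega_1,\ r\omega_2,\ r^\kappa\omega_3),\qquad r=e^u>0,\quad
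\omega\in S^2 .
\]
In these coordinates the linear flow $\dot\zeta=(2z,-2w,0)$ is given by
$\dot u=q$ and
\begin{equation}\label{sphere}
\dot\omega=\bigl((2-q)\omega_1,\ (-2-q)\omega_2,\ -\kappa q\,\omega_3\bigr),
\qquad
q=\frac{2(\omega_1^2-\omega_2^2)}{\omega_1^2+\omega_2^2+\kappa\omega_3^2}.
\end{equation}
Note that $|q|\le2$.

Let $\cN=\RR^2\times S^2$, with points $(v,\omega)$ and
$v=r(\cos\theta,\sin\theta)$. Off the \emph{binding} $\{v=0\}$, this is the
set of pairs $(\theta,\zeta)$ with $\zeta\ne0$. So $\cN$ is the result of
surgery along the circle $\{\zeta=0\}$.

Let $\eta=\eta(r^2)$ be a smooth concave nondecreasing function of $r^2$,
equal to $r^2$ for $r^2\le3/4$, and equal to $1$ exactly when $r\ge r_1$,
for some $r_1$. Its derivative $\eta_u$ with respect to $u$ satisfies
$0\le\eta_u\le2\eta$. The \emph{model flow} is given by \eqref{sphere} and
\begin{equation}\label{model}
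\dot\theta=-6\sin2\theta,\qquad \dot u=q+6(1-\eta)\cos2\theta .
\end{equation}
Equivalently,
\[
\dot v_1=(q+6-6\eta\cos2\theta)\,v_1,\qquad
\dot v_2=(q-6-6\eta\cos2\theta)\,v_2 .
\]
Near the binding $\eta\cos2\theta=v_1^2-v_2^2$, so the flow is smooth. For
$r\ge r_1$ it is \eqref{lin} with $m=2$. We use a metric equal to
$d\zeta^2+|\zeta|^2d\theta^2$ outside a compact set. The set $\{r\le1/2\}$
is the \emph{core}.

\subsubsection{} Let $e_1,e_2,e_3$ be the standard basis of $\RR^3$. We
name some fixed points, each up to signs. The point $P_i$ has $v=0$ and
$\omega=\pm e_i$. The point $Q_+$ has $\cos2\theta=1$, $r^2=2/3$ and
$\omega=\pm e_2$. The point $Q_-$ has $\cos2\theta=-1$, $r^2=2/3$ and
$\omega=\pm e_1$. An end of an orbit is \emph{outer} if $r$ tends to
$\infty$ or to a limit $\ge r_1$. The rates of the variations are as
follows.
\[
\begin{array}{l|l|c}
\text{end}&\text{rates}&\text{type}\\ \hline
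P_1&8,\ -1/4,\ -4,\ -4&1\\
P_2&4,\ 4,\ 1/4,\ -8&2\\
P_3&6,\ 2,\ -2,\ -6&2\\
Q_+&4,\ 1/4,\ -8,\ -12&1\\
Q_-&12,\ 8,\ -1/4,\ -4&2\\
\text{outer},\ \cos2\theta\to1&2,\ 0,\ -2,\ \le-10&1\\
\text{outer},\ \cos2\theta\to-1&\ge10,\ 2,\ 0,\ -2&2
\end{array}
\]
The types refer to $\gamma=1$ and to a weight $c$ which equals $c(\theta)$
outside the core, $1/2$ near $P_1$, and $1+\mu/8$ near $P_2$ and $P_3$.

In the future $\omega$ converges exponentially: to $\pm e_1$ if
$\omega_1\ne0$, and to $\pm e_3$ if $\omega_1=0\ne\omega_3$. In the past the
same holds with the indices $1$ and $2$ exchanged. Inserting these limits
in \eqref{model} gives all the ends of orbits off the binding.
\begin{itemize}
\item[-] If $v_1\ne0$, the future is $Q_+$ when $\omega=\pm e_2$, and is
outer otherwise. It has type $1$.
\item[-] If $v_1=0$, the future is outer, $Q_-$ or $P_1$ when
$\omega_1\ne0$, and is outer, $P_2$ or $P_3$ when $\omega_1=0$.
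\item[-] If $v_2\ne0$, the past is $Q_-$ when $\omega=\pm e_1$, and is
outer otherwise. It has type $2$.
\item[-] If $v_2=0$, the past is outer, $Q_+$ or $P_2$ when
$\omega_2\ne0$, and is outer, $P_1$ or $P_3$ when $\omega_2=0$.
\end{itemize}
In particular no orbit is $1\to2$. This is also true in the binding, where
non-constant orbits go from $P_2$ to $P_3$ or $P_1$, or from $P_3$ to
$P_1$.

\subsubsection{} We now extend $h$ to the core. Let $\eta_0(r^2)$ be smooth,
concave and nondecreasing, linear with $\eta_0(0)=0$ near $0$, and equal to
$1$ for $r^2\ge1/4$. Let $\chi_0(r^2)\ge0$ be supported where $\eta_0$ is
linear, with $\chi_0(0)=1$. For a small $\eps_0>0$ put
\[
h=k(\psi),\qquad
\psi=-\tfrac12+\eta_0\,\bigl(\cos2\theta+\tfrac12\bigr)-\eps_0\chi_0\,\omega_1^2 .
\]
This is smooth, and $\psi=\cos2\theta$ outside the core. Also $k'(\psi)>0$
near the binding.

The derivatives of the middle term of $\psi$ with respect to $v_1^2$ and
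$v_2^2$ are
\[
\tfrac32\eta_0'+2(\eta_0r^{-2}-\eta_0')\sin^2\theta,\qquad
-\tfrac12\eta_0'-2(\eta_0r^{-2}-\eta_0')\cos^2\theta ,
\]
and $\eta_0r^{-2}\ge\eta_0'$ by concavity. So for small $\eps_0$, viewing
$\psi$ as a function of $(v_1^2,v_2^2,\omega_1^2)$,
\begin{equation}\label{mono}
\frac{\partial\psi}{\partial(v_1^2)}\ge0,\qquad
\frac{\partial\psi}{\partial(v_2^2)}\le0,\qquad
\frac{\partial\psi}{\partial(\omega_1^2)}\le0 .
\end{equation}
All three inequalities are strict near the binding, and the first is strict
wherever $v_2\ne0$.

\subsection{Admissibility}

\begin{prop}\label{Pmodel}
Every orbit of the model flow is admissible.
\end{prop}

\begin{proof}
By symmetry we assume that $v_1,v_2\ge0$. Let $\xi\ne0$ be a bounded
variation. We show that the orbit is $2\to1$ and that, after replacing
$\xi$ by $-\xi$ if necessary,
\begin{equation}\label{signs}
\delta v_1\ge0,\qquad \delta v_2\le0,\qquad \delta(\omega_1^2)\le0
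\end{equation}
at all times. By \eqref{mono} this gives $dh(\xi)\ge0$. In each case we
also find a time at which $dh(\xi)>0$.

The components $\delta\omega$, and $\delta u$ away from the binding, are
bounded by a multiple of $|\xi|$. In the past $|\xi(t)|\le Ce^{t/2}$.

\medskip\noindent\emph{The sphere component.}
The vector $\delta\omega$ is a variation of \eqref{sphere}. The only rates
at least $1/2$ at the fixed points of \eqref{sphere} are those in the
direction of $\omega_1$, at $\pm e_2$ and $\pm e_3$. So $\delta\omega=0$ if
$\omega=\pm e_1$. Otherwise $\delta\omega$ lies in the invariant line
obtained by varying only $z$ in the linear flow. If $\omega_1=0$, this line
grows in the future with rate $2-q\ge2$ while $r$ stays bounded, so again
$\delta\omega=0$. In these two cases we put $a=0$.

In the remaining case $\delta\omega$ is induced by $\delta\log|z|=-a$, for
a constant $a$. Put
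\[
\beta=\frac{\partial u}{\partial\log|z|}
=\frac{\omega_1^2}{\omega_1^2+\omega_2^2+\kappa\omega_3^2}.
\]
Then $\dot\beta>0$, because $|\omega_2/\omega_1|$ and
$|\omega_3/\omega_1|$ have rates $-4$ and $(1-\kappa)q-2<0$. In all cases
\[
\delta q=-a\dot\beta,\qquad \delta(\omega_1^2)=-2a(1-\beta)\omega_1^2 .
\]

\medskip\noindent\emph{The radial component.}
On $\{v_1=0\}$ the component $\delta v_1$ splits off and grows with rate at
least $4$ (at least $10$ in our metric outside a compact set). So it
vanishes. Likewise $\delta v_2=0$ on $\{v_2=0\}$. If $v_1,v_2>0$, the
variation $\delta\tau$ of $\tau=\log\tan\theta$ is constant. We put
$\delta\tau=0$ in the other cases. Off the binding, let
\[
E(t)=\exp\Bigl(-\int_0^t6\eta_u\cos2\theta\Bigr).
\]
Linearizing \eqref{model} gives
\begin{equation}\label{du}
E\,\frac{d}{dt}\Bigl(\frac{\delta u}{E}\Bigr)
=-a\dot\beta-6(1-\eta)\sin^22\theta\;\delta\tau .
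\end{equation}
There are two boundary conditions.
\begin{itemize}
\item[(F)] If $\omega_1\ne0$ and the future is outer or $Q_-$, then
$\delta u/E\to0$ as $t\to+\infty$.
\item[(P)] If $\omega\ne\pm e_1$ and $v_2>0$, then $\delta u/E\to0$ as
$t\to-\infty$.
\end{itemize}
For (F), at an outer end $E$ is eventually constant and $|z|\to\infty$.
Boundedness forces $\delta z=0$, while $\delta w$ and $\delta\iota$ stay
bounded, so $\delta u\to0$. At $Q_-$ we have $\delta u\to0$ and
$E\to\infty$. For (P), the past is outer, so $\eta_u\to0$ and $E$ is
subexponential, while $\delta u$ decays exponentially.

\medskip\noindent\emph{Case 1: $v=0$.}
Here $\delta v=0$, so $a\ne0$, and we take $a>0$. The orbit goes from $P_2$
or $P_3$ to $P_1$. Then \eqref{signs} holds, and $dh(\xi)>0$.

\medskip\noindent\emph{Case 2: $v_1,v_2>0$.}
The orbit is $2\to1$. If $\omega_1\ne0$ and $\omega\ne\pm e_1$, both (F)
and (P) hold. Integrating \eqref{du} then shows that $a\,\delta\tau\le0$,
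and that $a=0$ if $\delta\tau=0$. Otherwise $a=0$ and one of (F), (P)
holds. In either case $\delta\tau=0$ would give $\xi=0$. So we may assume
that $\delta\tau=-1$ and $a\ge0$. Put
\[
\ell_1=\frac{\delta v_1}{v_1}=\delta u+\sin^2\theta,\qquad
\ell_2=\frac{\delta v_2}{v_2}=\delta u-\cos^2\theta .
\]
From \eqref{model} and \eqref{du} we get
\begin{align*}
E\,\frac d{dt}\Bigl(\frac{\ell_1}E\Bigr)
&=-a\dot\beta-6\sin^2\theta\,\bigl(4\eta\cos^2\theta-\eta_u\cos2\theta\bigr),\\
E\,\frac d{dt}\Bigl(\frac{\ell_2}E\Bigr)
&=-a\dot\beta-6\cos^2\theta\,\bigl(4\eta\sin^2\theta+\eta_u\cos2\theta\bigr).
\end{align*}
Both expressions are negative, because $0\le\eta_u\le2\eta$. If (F) holds,
then $\ell_1/E\to0$ in the future, so $\ell_1>0$. If (P) holds, then
$\ell_2/E\to0$ in the past, so $\ell_2<0$.

If only one of the two conditions applies, then $a=0$, and $\delta u/E$ is
nondecreasing by \eqref{du}. Under (F) this gives $\delta u\le0$, hence
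$\ell_2<0$. Under (P) it gives $\delta u\ge0$, hence $\ell_1>0$. So
\eqref{signs} always holds, and $d\psi(\xi)>0$ at all times. As $\psi$ goes
from $-1$ to $1$ along the orbit, $dh(\xi)>0$ at some time.

\medskip\noindent\emph{Case 3: $v_1=0<v_2$.}
The past has type $2$. If $\omega=\pm e_1$, then $a=0$ and $\delta u/E$ is
a non-zero constant, which we take negative. Otherwise (P) holds and
$\xi\ne0$ forces $a\ne0$. We take $a>0$, and then $\delta u/E$ is negative
and decreasing. In both cases $\omega_1\ne0$ and the conclusion of (F)
fails, so the future is $P_1$. Thus the orbit is $2\to1$, \eqref{signs}
holds with $\delta v_2<0$, and $dh(\xi)>0$ near $P_1$.

\medskip\noindent\emph{Case 4: $v_2=0<v_1$.}
The future has type $1$. If $\omega_1=0$, then $\delta u/E$ is a non-zero
constant, which we take positive. Otherwise (F) holds and $\xi\ne0$ forces
$a\ne0$. We take $a>0$, and then $\delta u/E$ is positive and decreasing.
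In both cases $\omega\ne\pm e_1$. Since $E\ge1$ for $t\le0$, the function
$\delta u$ does not tend to $0$ in the past. So the past end lies in the
binding, and it is $P_2$ or $P_3$. Thus the orbit is $2\to1$, \eqref{signs}
holds with $\delta v_1>0$, and $dh(\xi)>0$ near the binding.
\end{proof}

\section{Surgery and proof of Theorem B}\label{S7}

\subsection{The surgered flow}
Fix a smooth function $\sigma_0\colon\RR\to[0,1]$, equal to $0$ on
$(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Let $\eps>0$ be small. In the
$j$-th tube, replace the function $m_j$ in \eqref{lin} by
\[
(1-\sigma)m_j+2\sigma,\qquad \sigma=\sigma_0(\log|\zeta|/\log\eps).
\]
For $|\zeta|\le\eps^{2/3}$ the flow is now \eqref{lin} with $m=2$. In the
coordinate $\zeta/\eps$, it agrees with the model flow on $\{r\ge r_1\}$.
So we can replace this part of the tube by the corresponding part of
$\cN\times\RR/p_jT\ZZ$.

We obtain a closed $5$-manifold $\cB_\eps$, a fibration $\st$, a flow
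$\Phi$ with $\dot\st=1$, and functions $c$ and $h$. We use the cone metric
multiplied by $\eps^{-2}$, which agrees with the metric of the model away
from a compact subset of $\cN$. Let $\varrho_\eps\ge1$ be a \emph{scale
function}. It equals $\varrho(|\zeta|)/\eps$ in the tubes, except on a
fixed compact subset of $\cN$, where it is a fixed smooth function, and it
is constant outside the tubes. The derivative of $\log\varrho_\eps$ along
the flow is bounded independently of $\eps$.

\begin{prop}\label{Pmain}
For small $\eps$, system \eqref{sys} with $\gamma=1$ is uniformly
hyperbolic of index $2$ over $\cB_\eps$.
\end{prop}

\begin{proof}
In our metric, $dh$ is small where $\varrho_\eps$ is large. We first
correct this by a constant factor on each orbit.

\begin{af}
There is $C$, independent of $\eps$, such that along any orbit the values
of $\varrho_\eps$ at the points where $dh\ne0$ differ by a factor at most
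$C$.
\end{af}

Outside the cores, $dh$ is supported in $\{-0.6\le\cos2\theta\le-0.4\}$. An
orbit crosses this set at most once, and in bounded time. This proves the
claim for orbits which miss the cores. Orbits in the binding, or with
$\cos2\theta\equiv\pm1$, have $dh\ne0$ only inside the cores, where
$\varrho_\eps$ is bounded.

Consider any other orbit which meets a core. In the core, \eqref{model}
gives $\dot u\le-1$ if $\cos2\theta\le-2/3$, and $\dot u\ge1$ if
$\cos2\theta\ge2/3$. Following the orbit forwards in the first case and
backwards in the second, we find a time at which it is in the core and
$|\cos2\theta|\le2/3$. The crossing above happens within a bounded time of
this one. So $\varrho_\eps$ is bounded wherever $dh\ne0$, and the claim is
proved.

For each orbit, let $\rho$ be the value of $\varrho_\eps$ at some point
where $dh\ne0$, and put $\rho=1$ if there is none. Let $\cX_\eps$ be the
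family of sequences given by \eqref{sys} along all orbits, with $h$
replaced by $\rho h$. We apply Lemma \ref{Llimit}. Take $\eps_n\to0$ and
$x_n\in\cB_{\eps_n}$. After passing to a subsequence, one of the following
holds.
\begin{itemize}
\item[(a)] The points $x_n$ converge to a point of $\cB_0$ off the axes.
Then the variational equation converges, on bounded time intervals, to that
of $X$ in the cone metric.
\item[(b)] The points $x_n$ lie in a tube, with $|\zeta(x_n)|\to0$ and
$|\zeta(x_n)|/\eps_n\to\infty$, and $\sigma(x_n)$ converges to some
$\sigma$. Divide $\zeta$ by $|\zeta(x_n)|$. The derivative of the cutoff
contributes $O(1/|\log\eps_n|)$ to the variational equation. So the limit
is the equation of Lemma \ref{Lcone}(b), with $m=(1-\sigma)m_j+2\sigma$.
\item[(c)] The points $x_n$ converge to a point of the model. Then the
limit is the equation of the model flow.
\end{itemize}
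In each case the limit orbit is admissible, by Lemma \ref{Lcone} or
Proposition \ref{Pmodel}.

It remains to look at the term $\rho_n\,dh$. We may assume that
$\rho_n/\varrho_{\eps_n}(x_n)$ converges in $[0,\infty]$. If the limit is
finite and positive, this term converges to a positive multiple of $dh$
along the limit orbit. Otherwise, by the claim, $dh$ vanishes on any given
time interval for large $n$, and hence also along the limit orbit. In both
cases the limit system is hyperbolic of index $2$, by Lemma \ref{Ladm}.
Since every sequence $(\eps_n,x_n)$ has such a convergent subsequence, the
families $\cX_\eps$ are uniformly bounded. Lemma \ref{Llimit} shows that
$\cX_\eps$ is uniformly hyperbolic for small $\eps$.

Fix such an $\eps$. The factors $\rho$ lie in a compact subset of
$(0,\infty)$, and the change of variable $y\mapsto y/\rho$ removes them.
\end{proof}

\subsection{Partial hyperbolicity}

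\subsubsection{} The construction of $X$, of the model and of $\Phi$ keeps
its form under time reversal, if we make the substitutions
\[
\theta\mapsto\theta+\tfrac\pi2,\qquad z\leftrightarrow w,\qquad
(S,\varphi,\st)\mapsto(-S,-\varphi,-\st).
\]
So, for $\mu$ and then $\eps$ small enough, Proposition \ref{Pmain} holds
both for $\Phi$, with some $c$ and $h$, and for the reversed flow, with
some $\bar c$ and $\bar h$.

Let $B=\{\st=0\}\subset\cB_\eps$ and $g=\Phi_T|_B$. Extend $\Phi$ to
$\cB_\eps\times\RR^2$ by
\[
\dot y_u=y_u+h,\qquad \dot y_s=-y_s-\bar h .
\]
The time-$T$ map over $B$ has the form $(x,y)\mapsto(g(x),Ay+H(x))$ with
$H$ smooth. It descends to a diffeomorphism $f$ of $B\times\TT^2$.

\subsubsection{} Weight the derivative of this flow by $\exp(-\int c)$. It
is a triangular extension of \eqref{sys} by the $y_s$ direction, which is
contracted. By Proposition \ref{Pmain} and (D2) it is uniformly hyperbolic
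of index $2$. This gives a dominated splitting $E^{cs}\oplus E^u$ for $f$
with $\dim E^u=2$. As $c\ge1/2$, the bundle $E^u$ is uniformly expanded.

The reversed flow gives in the same way a dominated splitting
$E^s\oplus E^{cu}$, with $E^s$ two-dimensional and uniformly contracted.
The bundle $E^{cs}$ contains every vector which stays bounded in the
future, so $E^s\subset E^{cs}$. Likewise $E^u\subset E^{cu}$. Hence
$E^c=E^{cs}\cap E^{cu}$ is a two-dimensional bundle, and
$E^s\oplus E^c\oplus E^u$ is partially hyperbolic. This proves (iii).

\subsection{Topology}

\subsubsection{} The axis $\gamma_j\times O_j$ meets $B_0$ in $p_j$
circles, each of which projects homeomorphically onto $\gamma_j$. The
manifold $B$ is obtained from $B_0$ by replacing a neighborhood
$S^1\times D^3$ of each circle by $D^2\times S^2$. So $\pi_1(B)$ is the
quotient of $\pi_1(B_0)=\ZZ^2\rtimes\pi_1(F)$ by the classes of these
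circles.

A circle over $\gamma_j$ acts on $\ZZ^2$ by conjugation as $A^{\pm n_j}$.
So $(A^{n_j}-I)\ZZ^2$ dies in the quotient. Two of the $n_j$ are
consecutive, so $(A-I)\ZZ^2=\ZZ^2$ dies. By \eqref{pi1F},
$\pi_1(B)\cong G$.

\subsubsection{} Vector fields with $\dot\st=1$ form a convex set, so their
return maps are isotopic. Let $B^\circ$ be the complement of the tubes,
which is contained in both $B_0$ and $B$. Choose a vector field on $\cB_0$
with $\dot\st=1$ which equals $\partial_\st$ on the tubes. It also defines
a vector field on $\cB_\eps$. So $g$ is isotopic to a map which preserves
$B^\circ$, and whose restriction to $B^\circ$ extends to a map of $B_0$
isotopic to the return map $g_0$ of $S$.

The map $g_0$ covers the identity of $F$ and acts as $A$ on the fibers.
Since $\pi_1(B)$ is a quotient of $\pi_1(F)$, this proves (i). The
Lefschetz number of $g_0^n$ is
\[
\chi(F)\,(2-\lambda^n-\lambda^{-n}).
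\]
As $\chi(F)<0$, the number $\lambda$ is an eigenvalue of $g_0$ on the
homology of even degree, hence on $H_2(B_0;\RR)$. By excision
$H_2(B_0,B^\circ)=0$ and $H_3(B,B^\circ)=0$. So $H_2(B^\circ)$ maps onto
$H_2(B_0)$ and injects into $H_2(B)$, and $\lambda$ is an eigenvalue of
$g_*$ on $H_2(B;\RR)$. This proves (ii) and completes the proof of
Theorem B. \qed

\subsubsection{} The second center direction, that of $\iota$, is needed
here because the torus fibers are killed using $\chi(F)<0$. It also lets us
move the marks along the monodromy. We see no way to remove it.

\begin{quest}\label{Q}
Must a closed manifold carrying a partially hyperbolic diffeomorphism with
one-dimensional center have infinite fundamental group?
\end{quest}

A positive answer would also exclude Anosov flows on simply connected
manifolds, a problem recorded as open in \cite{GORH}.

\end{document}
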